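# Optimal Strichartz estimates inside strictly convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Dirichlet Strichartz estimates on an arbitrary compact manifold with smooth strictly convex boundary. Up to endpoints, we determine the range of exponents for the wave equation in dimensions $d=2$ and $d\ge5$, and for the semiclassical Schrödinger equation in dimensions $d\ge3$. The loss is $1/10$ for planar waves, zero for waves when $d\ge 5$, and $1/6$ for Schrödinger. The last value was conjectured by Ivanovici.

## 1. Results

Let $\Omega$ be a smooth compact Riemannian manifold of dimension $d\ge2$ whose boundary has positive definite second fundamental form. Let $\Delta$ be its Dirichlet Laplacian. For $0<h\le1$ and $u_0=\mathbf 1_{[1/2,2]}(h\sqrt{-\Delta})u_0$, consider

$$\text{(W)}\quad u=e^{-it\sqrt{-\Delta}}u_0,\qquad\qquad \text{(S)}\quad u=e^{ith\Delta}u_0 .$$

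Put $\alpha=\frac12-\frac1r$ and $\beta=\beta(q,r)=d\alpha-\frac1q$. The problem is to find the pairs $2\le q,r\le\infty$ for which

$$\|u\|_{L^q([0,1];L^r(\Omega))}\le Ch^{-\beta}\|u_0\|_{L^2}.\tag{1}$$

Without boundary, the answer is $\frac1q\le\frac{d-1}2\alpha$ for (W) and $\frac1q\le\frac d2\alpha$ for (S), apart from one forbidden endpoint. These conditions remain necessary in $\Omega$.

**Known results for (W).**

- Blair, Smith and Sogge [BSS1] proved (1) for $d=2$ and $\frac1q\le(\frac12-\frac16)\alpha$.
- Building on [ILP1], Ivanovici, Lascar, Lebeau and Planchon [ILLP] proved it for $d\ge3$ and $\frac1q<(\frac{d-1}2-\frac14+\frac1{4d})\alpha$. The Neumann analogue is in [IS].
- Ivanovici [I1, I2] showed that $\frac1q\le\frac{d-1}2\alpha-\frac16(\frac14-\frac1r)$ is necessary when $r>4$.
- In the two-dimensional Friedlander model, $\frac1q\le(\frac12-\frac19)\alpha$ is sufficient [ILP2] and $\frac1q\le(\frac12-\frac1{10})\alpha$ is necessary [ILP3].

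**Known results for (S).**

- Gallery modes force a loss of $1/6$ [I1].
- In the Friedlander model, (1) holds for $\frac1q\le(\frac d2-\frac14)\alpha$ [I3]. Estimates with larger losses hold in general domains [BSS2].
- For the one-dimensional model, [I4] reduces the loss to $\frac16+\frac5{114}$. It conjectures the loss $\frac16+\varepsilon$ in all dimensions, as a consequence of Lindelöf-type bounds for exponential sums.

Define

$$\gamma(r)=\begin{cases}\frac25\alpha&\text{for (W), } d=2,\\[2pt] \frac{d-1}2\alpha-\frac12\left(\frac14-\frac1r\right)_+&\text{for (W), } d\ge3,\\[2pt] \left(\frac d2-\frac16\right)\alpha-\frac23\left(\frac18-\frac1r\right)_+&\text{for (S).}\end{cases}$$

**Theorem 1.** *Estimate (1) holds whenever $2\le q,r\le\infty$ and $\frac1q<\gamma(r)$.*

**Theorem 2.** *On every such $\Omega$, estimate (1) fails for (W) if $d=2$ and $\frac1q>\frac25\alpha$. It fails for (S) if $\frac1q>(\frac d2-\frac16)\alpha$.*

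When $\frac1q=\gamma(r)$, Theorem 1 and Hölder's inequality give (1) with an extra factor $h^{-\varepsilon}$. Since $q\ge2$, the terms $(\cdot)_+$ impose no restriction for (W) with $d\ge5$ or for (S) with $d\ge3$. The following ranges are therefore optimal up to equality.

| Equation | Case | Range |
|---|---|---|
| (W) | $d=2$, all $r$ | $\frac1q<(\frac12-\frac1{10})\alpha$ |
| (W) | $d\ge5$, all $r$; or $d=3,4$, $r\le4$ | $\frac1q<\frac{d-1}2\alpha$ |
| (S) | $d\ge3$, all $r$; or $d=2$, $r\le8$ | $\frac1q<(\frac d2-\frac16)\alpha$ |

In dimension three we obtain, up to $h^{-\varepsilon}$, the conformal $L^4_{t,x}$ estimate for waves and the $L^2_tL^8_x$ estimate for (S).

We do not determine the optimal range for (W) with $d=3,4$ and $r>4$, or for (S) with $d=2$ and $r>8$. We also do not prove the pointwise bound conjectured in [I4]. Our argument uses no bounds for exponential sums.

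**Method.** We decompose the solution according to the angle $\theta$ at which rays hit the boundary and their current angle $\mu$ with it.

- A single bounce is treated as in [BSS1].
- For longer times we use a Stein–Tomas argument and the Airy–Poisson formula of [ILP2, ILLP]. Caustics are cut up according to a Hessian determinant, in the manner of [PS].
- When many reflected Schrödinger waves overlap, a bilinear interpolation inequality reduces the problem to a one-dimensional estimate along a single tube. This step, related in spirit to the Kakeya–Nikodym bounds of [BS], replaces the exponential sums.

## 2. Reduction to gallery modes

We may assume that $h$ is small. We write $\equiv$ for equality up to *negligible*, that is $O(h^\infty)$, errors. The letter $\chi$ denotes smooth cutoffs. Put $m=d-1$. Put $\nu=d-2$ for (W) and $\nu=d-1$ for (S).

Use boundary normal coordinates $(x,y)$, with $\Omega=\{x\ge0\}$, and extend the metric to $x<0$. Write $z=(t,y)$ and $p=(x,z)$. After conjugating by the volume density, the equation is $Pu=0$, where $P=h^2D_x^2+R(x,z,hD_z)$ is symmetric.

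We use the boundaryless Strichartz estimate (see [KTZ]):

$$\|w\|_{L^qL^r}\lesssim h^{-\beta}\big(\|w\|_{L^2}+h^{-1}\|Pw\|_{L^1L^2}\big),\qquad \tfrac1q\le\tfrac{\nu+1}2\alpha\quad(\text{strictly if }q=2).\tag{2}$$

Here $w$ is compactly supported and microlocalized in a compact set on which the time frequency does not vanish.

By Rellich's identity, the trace $g=h\partial_xu|_{x=0}$ is $O(\|u_0\|_2)$ in $L^2_{\rm loc}$. Take a microlocal partition of unity, tangential near the boundary. Three kinds of pieces are standard.

- In the interior, (2) applies to $\chi u$.
- At elliptic boundary points, $u$ is negligible.
- At hyperbolic points, the Cauchy problem in $x$ with data $(0,g)$ extends $u$ microlocally across the boundary as an $L^2$-bounded solution, so (2) applies.

It remains to work near one glancing covector, lying over a boundary point $p_0$.

### 2.1. Quasimodes

We use the following theorem of Melrose and Taylor [MT, Chapter 4]. See [ILLP, Theorem 2.1] for this normalization, and also [G, Appendix C]. The quasimodes of [ILLP] are stationary, and we multiply them by their time oscillation.

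**Theorem A.** *Near $(p,\omega,\eta)=(p_0,0,\eta_0)$, with $\eta_0\in\mathbb R^m\setminus0$, there are smooth real functions $\Psi$ and $\zeta=\omega-xb$, with $b>0$, and symbols $a_0,a_1$ of order zero, such that:*

1. *$\nabla_z\Psi(p_0,0,\eta_0)$ is the given glancing covector, and $\det\partial_y\partial_\eta\Psi\ne0$. The symbol $a_0$ is elliptic and $a_1|_{x=0}=0$.*
2. *The eikonal and transport equations for*
$$G=e^{i\Psi/h}\big(a_0\,Ai(-h^{-2/3}\zeta)-ih^{1/3}a_1\,Ai'(-h^{-2/3}\zeta)\big)$$
*hold in $\{\zeta\ge0\}$ and to infinite order at $x=0$. Thus $PG=e^{i\Psi/h}(r_0Ai+r_1Ai')$, with symbols $r_j$ that are $O(h^\infty)$ on $\{\zeta\ge0\}$ and $O(h^\infty+|x|^\infty)$ everywhere. In particular $PG\equiv0$.*
3. *For (W), $\Psi$ and $\zeta$ are homogeneous of degrees $1$ and $2/3$ under $(\omega,\eta)\mapsto(s^{2/3}\omega,s\eta)$.*

Normalize $\Psi(p_0,\cdot)=0$ and put $\Psi_0=\Psi|_{x=0}$. We have

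$$G=\frac{h^{-1/3}}{2\pi}\int e^{i\varphi/h}(a_0+\xi a_1)\,d\xi,\qquad \varphi=\Psi+\frac{\xi^3}3-\xi\zeta .$$

At $x=0$ the eikonal equations read $\partial_x\Psi=0$ and $R(0,z,\nabla_z\Psi_0)=-\omega b^2$. So at $\omega=0$ the map $\eta\mapsto\nabla_z\Psi_0$ parametrizes the cone or paraboloid $\{R=0\}$, and $\partial_\omega\nabla_z\Psi_0$ is transversal to it. Consequently

$$\Psi=\Psi_0+O(x^2),\qquad \det\partial_z\partial_{(\omega,\eta)}\Psi_0\ne0,\qquad\det\partial_p\partial_{(\xi,\omega,\eta)}\varphi\ne0.\tag{3}$$

For $s\ge0$ write $Ai(-s)=M(s)\sin(L(s)/2)$. Here $M>0$ is an elliptic symbol of order $-1/4$, $L$ is increasing, $L(0)=\pi/3$, and $L(s)-\frac43s^{3/2}-\frac\pi2$ is a symbol of order $-3/2$ at infinity. The zeros $s_k>2$ satisfy $L(s_k)=2\pi k$ and $|Ai'(-s_k)|\sim s_k^{1/4}$.

Extend $L$ smoothly to $s<0$, with values in $(0,\pi)$ and constant for $s\le-1$. Put $\mathcal L(\omega)=L(h^{-2/3}\omega)$ and $\omega_k=h^{2/3}s_k$. Then $\omega_{k+1}-\omega_k\sim h/\sqrt{\omega_k}$, and Poisson summation gives

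$$\sum_{N\in\mathbb Z}e^{-iN\mathcal L(\omega)}=2\pi\sum_{k\ge1}\frac{\delta_{\omega_k}}{\mathcal L'(\omega_k)}\qquad(\omega>0).\tag{4}$$

### 2.2. Every solution is locally a sum of modes

For $f=(f_k)\in\ell^2L^2(\mathbb R^m)$, and $\chi=1$ near $\eta_0$, set

$$\mathcal Ef=h^{-\frac m2-\frac13}\sum_{\omega_k\le\theta_0^2}\int G(p,\omega_k,\eta)\,\frac{f_k(\eta)}{Ai'(-s_k)}\,\chi(\eta)\,d\eta .$$

Then $P\mathcal Ef\equiv0$ and $\mathcal Ef|_{x=0}=0$.

**Proposition 3.** *Let $\theta_0$ be small. For each solution $u$ there is $f$, with $\|f\|\lesssim\|u_0\|_2$, such that $u\equiv\mathcal Ef$ in $x\ge0$, microlocally in a fixed neighbourhood of the glancing point.*

*Proof.* For functions $v(S,Y)$ on $\mathbb R\times\mathbb R^m$ put

$$J_Dv(z)=h^{-d}\int e^{i(\Psi_0-S\omega-Y\cdot\eta)/h}\,\chi\, a_0|_{x=0}\;v\,dS\,dY\,d\omega\,d\eta .$$

Define $J_N$ in the same way, with amplitude $(a_0b-ih\partial_xa_1)|_{x=0}$. By (3), both are Fourier integral operators that are elliptic at the base point $(S,Y,\omega,\eta)=(0,0,0,\eta_0)$.

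Let $e_k=e^{i\omega_kS/h}$ and $\iota c=\sum_{\omega_k\le\theta_0^2}e_k(S)c_k(Y)$. If $f_k$ is a suitable constant times the unitary semiclassical Fourier transform of $c_k$, then $h\partial_x\mathcal Ef|_{x=0}\equiv J_N\iota c$ near the glancing point.

Let $\mathcal U=e^{-i\mathcal L(hD_S)}$. It moves frequency $\omega>0$ to the right by $h\mathcal L'(\omega)\sim\sqrt\omega$. Take $\theta_0\ll\delta\ll1$. Call $v$ *invariant* if $(1-\mathcal U)v\equiv0$ microlocally in

$$\mathcal V=\{|S|,|Y|,|\eta-\eta_0|<\delta,\ |\omega|<\theta_0^2\}.$$

*Step 1: $J_D^*g$ and $J_D^*J_N\iota c$ are invariant.* Let $v$ be microlocalized in $\mathcal V$. Define $W$ on $x\ge0$ by the formula for $J_Dv$, with $e^{i\Psi_0/h}a_0$ replaced by

$$G(p,\omega,\eta)\,\frac{1-e^{i\mathcal L(\omega)}}{Ai(-h^{-2/3}\omega)}.$$

Then $W|_{x=0}=J_D(1-\mathcal U^*)v$.

For $\omega\ge0$ the fraction equals $-2ie^{i\mathcal L/2}/M$. For $\omega\le h^{2/3}$, the ratio $Ai(-h^{-2/3}\zeta)/Ai(-h^{-2/3}\omega)$ is $O(\exp(-cxh^{-2/3}))$, and each derivative in $(\omega,\eta)$ costs at most $h^{-2/3}$. The same holds with $h^{1/3}Ai'$ in the numerator. Theorem A therefore gives $PW\equiv0$ on $x\ge0$.

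Integration by parts in $(\omega,\eta)$, using (3), and the decay of $Ai$ show that $W\equiv0$ on $x\ge 0$ outside an $O(\delta)$ neighbourhood of $p_0$. Green's formula now gives $\langle g,J_D(1-\mathcal U^*)v\rangle\equiv0$. The same argument applies to $\mathcal Ef$ in place of $u$.

*Step 2: coefficients of an invariant function.* Let $H(S)$ be a smooth step, equal to $0$ for $S<-\delta/2$ and to $1$ for $S>-\delta/4$. For $\omega_k\le\theta_0^2$ define

$$(\mathcal Cv)_k=\frac1{h\mathcal L'(\omega_k)}\int\overline{e_k}\,[H,\mathcal U]v\,dS=\int v\,\overline{\phi_k}\,dS,$$

where

$$\phi_k=m_k(hD_S)(H'e_k),\qquad m_k(\omega)=\frac{e^{i\mathcal L(\omega)}-1}{i\mathcal L'(\omega_k)(\omega-\omega_k)}.$$

Since $m_k(\omega_j)=\delta_{jk}$, we have $\mathcal C\iota=I$.

The function $\phi_k$ is microlocalized in $|S|<\delta$ and $|\omega-\omega_k|\le h^{3/4}$. There $|(h\partial_\omega)^jm_k|\lesssim\theta_0^j$, so $|\partial_S^j(\overline{e_k}\phi_k)|\lesssim\delta^{-1-j}$. The numbers $\omega_k/h$ are $\gtrsim1/\delta$ apart. Almost orthogonality gives

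$$\|\mathcal C\|_{L^2\to\ell^2L^2}\lesssim\delta^{-1/2},\qquad\|\iota\|_{\ell^2L^2\to L^2(|S|\le4\delta)}\lesssim\delta^{1/2}.\tag{5}$$

We claim that an invariant $v$ satisfies $v\equiv\iota\mathcal Cv$ microlocally near the base point.

Cutoffs in $(Y,\eta,\omega)$ commute with $\mathcal U$, and those equal to $1$ near the base point do not affect the claim. So we may assume that $v$ has frequencies $|\omega|<\theta_0^2/2$ and that $(1-\mathcal U)v\equiv0$ for $|S|<\delta$. On $\omega\le2h^{2/3}$ the multiplier $1-\mathcal U$ has an inverse that is smooth at scale $h^{2/3}$. That part of $v$ is thus negligible for $|S|<\delta$, and we may also assume $\omega\ge h^{2/3}$.

Cut $H$ off between $\delta/4$ and $\delta/2$ to obtain $\tilde H$. Then $(1-\mathcal U)\tilde Hv\equiv F+F'$, where $F=[H,\mathcal U]v$ lives in $S<-\delta/8$ and $F'$ lives in $S>\delta/8$. Apply $\sum_{0\le N\le1/h}\mathcal U^N$.

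Each application of $\mathcal U$ moves these functions to the right by at least $ch^{1/3}$. By nonstationary phase, the following terms are negligible near $S=0$: the remainder of the telescoping sum, all $\mathcal U^NF'$ with $N\ge0$, and all $\mathcal U^NF$ with $N<0$. So $v\equiv\sum_{|N|\le 1/h}\mathcal U^NF$ near $S=0$. By (4), this sum is $\equiv\iota\mathcal Cv$ there, which proves the claim.

*Step 3: conclusion.* The operator $J_D^*J_N$ is pseudodifferential and elliptic. Near $\overline{\mathcal V}$ it equals $b_0(I+B)$, where $b_0\ne0$ is a constant, $\|B\|\lesssim\delta$, and $B$ acts within $|S|\le4\delta$. By (5), $\|\mathcal CB\iota\|\lesssim\delta$. Define

$$c=b_0^{-1}(I+\mathcal CB\iota)^{-1}\mathcal CJ_D^*g .$$

Then $\|c\|\lesssim\|u_0\|_2$. The function $v=b_0(I+B)\iota c-J_D^*g$ is invariant and satisfies $\mathcal Cv=0$. By Step 2, $g\equiv J_N\iota c$ near the glancing point.

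Thus $u-\mathcal Ef$ has microlocally vanishing Cauchy data on $x=0$, and its extension by zero solves $Pw\equiv0$ microlocally. By strict convexity, the bicharacteristic through the glancing point enters $x<0$, where $w=0$. Propagation of singularities and elliptic regularity give $w\equiv0$ near that point. ∎

It remains to prove $\|\mathcal Ef\|_{L^qL^r}\lesssim h^{-\beta}\|f\|$ in $x\ge0$, near $p_0$. We may shrink $\theta_0$ and the neighbourhoods of $p_0$ and $\eta_0$ as needed.

## 3. Decomposition and the main estimate

Fix a small $\varepsilon>0$ and put $\mu_*=h^{1/3-\varepsilon}$. We write $A\lessapprox B$ for $A\le C_\varepsilon h^{-C\varepsilon}B$.

Let $\theta\in[\mu_*,2\theta_0]$ be dyadic. Take a partition of unity $\chi_\theta(\omega)$ supported in $\omega\sim\theta^2$, or in $|\omega|\lesssim\theta^2$ when $\theta=\mu_*$. Put $\lambda=\theta^3/h$. There are $O(\lambda)$ modes in the support of $\chi_\theta$. Define

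$$E_\theta f=h^{-d/2}\theta^{-1/2}\chi(x/\theta^2)\sum_k\chi_\theta(\omega_k)\iint e^{i\varphi(p,\xi,\omega_k,\eta)/h}\,a\,\psi(\xi)\,f_k(\eta)\,d\xi\,d\eta .$$

Here $a$ is $a_0+\xi a_1$ times cutoffs in $p$ and $\eta$, and $\chi=1$ on a large interval. The bump $\psi$ is adapted to $|\xi|\lesssim\theta$ and equals $1$ near all critical points in $\xi$, so it affects $E_\theta$ negligibly.

On $x\ge0$, near $p_0$, we have $\mathcal Ef\equiv\sum_\theta E_\theta f^\theta$. Here $\|f^\theta\|\lesssim\|f\|$ for $\theta>\mu_*$, and $\|f^{\mu_*}\|\lessapprox\|f\|$.

Let $E_{\theta,\mu}$ denote the same operator with $\psi$ adapted to $|\xi|\lesssim\mu$, where $\mu\lesssim\theta$. Put $\rho=\mu/\theta$.

**Lemma 4.** *If $I$ is a time interval of length $T\ge\theta$, then $\|\mathbf 1_IE_{\theta,\mu}f\|_{L^2}^2\lesssim T\rho\|f\|^2$.*

*Proof.* Integration by parts in $\eta$ shows that the kernel of $E_{\theta,\mu}E_{\theta,\mu}^*$ on $I\times I$ is negligible unless $|y-y'|\lesssim T$. So it suffices to work in a ball of radius $T$. Subtract from $\Psi$ its value at the centre, absorbing a unimodular factor into $f$. Then $|\partial_\omega\varphi|\lesssim T$.

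Choose a Schwartz function $\varrho$ with $\hat\varrho=1$ on a large interval. Up to a negligible error, evaluating $e^{i\varphi/h}a$ at $\omega_k$ is the same as integrating it against $\varrho_k=\frac Th\varrho(\frac Th(\omega-\omega_k))$. The $\omega_k$ are $\gtrsim h/T$ apart, so

$$\Big\|\psi(\xi)\sum_k\chi_\theta(\omega_k)\varrho_k(\omega)f_k(\eta)\Big\|_2^2\lesssim\mu\frac Th\|f\|^2 .$$

By (3) and Hörmander's $L^2$ theorem [H], the operator with kernel $e^{i\varphi/h}a$ has norm $O(h^{(d+1)/2})$. Multiplying these factors gives the result. ∎

**Lemma 5.** *If $|I|\lesssim\theta$ and $(q,r)$ is as in (2), then $\|\mathbf 1_IE_\theta f\|_{L^qL^r}\lesssim h^{-\beta}\|f\|$.*

*Proof.* Let $w=\chi((t-t_I)/\theta)E_\theta f$, with $t_I\in I$. Since $PG\equiv0$, only commutators with the cutoffs contribute to $Pw$. They have size $O(h/\theta)$, because $\partial_x\varphi=O(\theta)$ and $h\le\theta^3$. Lemma 4 gives $\|w\|_2\lesssim\theta^{1/2}\|f\|$ and $\|Pw\|_2\lesssim h\theta^{-1/2}\|f\|$. Now apply (2). ∎

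We choose large constants $C_1\ll C_2\ll C_3$, and then $\theta_0$ small.

Let $A_\mu$ be Littlewood–Paley projections to $|hD_x|\sim\mu$, for dyadic $\mu$ with $\max(C_1\theta^2,\mu_*)\le\mu\lesssim\theta$. The lowest one includes all smaller frequencies. Since $\partial_x\varphi=b\xi+O(\theta^2)$, nonstationary phase gives

$$E_\theta\equiv\sum_\mu A_\mu E_\theta,\qquad A_\mu E_\theta\equiv A_\mu E_{\theta,\mu}.\tag{6}$$

In the second formula we may take $\psi$ supported in $|\xi|\sim\mu$, except for the lowest $\mu$. We may also take any wider cutoff.

Let $I,J$ be time intervals of length $T$, at distance $\sim T$, with $C_3\theta\le T\le1$. Put

$$K=\mathbf 1_IA_\mu E_\theta E_\theta^*A_\mu\mathbf 1_J,\qquad n=T/\theta,\qquad\mathcal F=h^{-d}(h/T)^{(\nu+1)/2}.$$

So $n$ is comparable to the number of reflections, and $\mathcal F$ is the boundaryless dispersive bound. Let $\|\cdot\|_{q,r}$ denote the operator norm from $L^{q'}L^{r'}$ to $L^qL^r$.

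**Proposition 6.** *For (W),*
$$\|K\|_{4,4}\lessapprox(T\mathcal F)^{1/2},\qquad\|K\|_{\infty,\infty}\lessapprox\mathcal F(T/h)^{1/4},$$
*and if $d=2$ then also $\|K\|_{5,\infty}\lessapprox h^{-8/5}$. For (S),*
$$\|K\|_{8,8}\lessapprox T^{1/4}\mathcal F^{3/4}(T/h)^{1/8},\qquad\|K\|_{\infty,\infty}\lessapprox\mathcal F(T/h)^{1/3}.$$

*Proof of Theorem 1, assuming Proposition 6.* Lemma 5 gives $\|K\|_{\infty,2}\lesssim1$. The function $\gamma$ is piecewise affine in $1/r$. At each of its vertices we now have, for some $q_1$ with $1/q_1\le\gamma(r)$,

$$\|K\|_{q_1,r}\lessapprox T^{2/q_1}h^{-2d\alpha}(h/T)^{2\gamma(r)}.$$

By interpolation, such a bound holds for every $r$. By Hölder's inequality it persists when $q_1$ is decreased. Taking $1/q_1=\min(\gamma(r),1)$ gives $\|K\|_{q_1,r}\lessapprox h^{-2\beta(q_1,r)}$.

Since $T\ge h^{1/3}$, the $(\infty,\infty)$ and $(\infty,2)$ bounds give $\|K\|_{\infty,r}\lessapprox h^{-2\beta(\infty,r)+c}$ for $r>2$, with $c>0$ independent of $\varepsilon$. Interpolate in $q$. If $1/q<\gamma(r)$ and $\varepsilon$ is small, we obtain $\|K\|_{q,r}\lesssim h^{-2\beta+c'}$ with $c'>0$.

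On intervals of length $O(\theta)$, apply Lemma 5 with an exponent $r_1$ slightly smaller than $r$, followed by Bernstein's inequality. This bounds $A_\mu E_\theta$ by $\mu^{1/r_1-1/r}h^{-\beta}$.

Now make a Whitney decomposition of the $(t,t')$ plane, stopped at scale $C_3\theta$. Since $q\ge2$, the sum of the blocks of one scale has norm at most a constant times their supremum. There are $O(\log\frac1h)$ scales. So $\|A_\mu E_\theta f\|_{L^qL^r}\lesssim\theta^{c''}h^{-\beta}\|f\|$ for some $c''>0$.

For each $\theta$ there are $O(\log\frac1\theta)$ values of $\mu$. Summing over $\mu$ and $\theta$ proves the theorem. ∎

## 4. Kernel estimates

By (6), it suffices to estimate $\mathcal K=\mathbf 1_IE_{\theta,\mu}E_{\theta,\mu}^*\mathbf 1_J$. Lemma 4 gives

$$\|\mathcal K\|_{2,2}\lesssim T\rho.\tag{7}$$

For (S), put $\sigma=\eta$. For (W), rotate $\eta_0$ to the first axis and write $\eta=\kappa(1,\sigma)$. In both cases $\sigma\in\mathbb R^\nu$.

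Let $V$ be the normal to $\{R=0\}$ at the glancing covector, with $t$-component $1$. At the base point, $V\cdot\nabla_z\partial_\eta\Psi_0=0$, and so $V\cdot\nabla_z\partial_\omega\Psi_0\ne0$ by (3). The matrix $V\cdot\nabla_z\partial_\sigma^2\Psi_0$ is definite, by the curvature of the cone or paraboloid.

Integration by parts in $\eta$ shows that $\mathcal K(p,p')\equiv0$ unless $(z-z')/(t-t')$ is close to $V$. We may therefore restrict $p$ and $p'$ to balls $B$ and $B'$ of radius $cT$ on which this holds. Each ball has $O(1)$ partners. On $B\times B'$, the function $\Theta=\Psi(p,\cdot)-\Psi(p',\cdot)$ satisfies

$$|\partial^j_{\omega,\eta}\Theta|\lesssim T,\qquad|\partial_\omega\Theta|\sim T,\qquad Q:=T^{-1}\partial_\sigma^2\Theta\ \text{ is uniformly definite}.\tag{8}$$

If $\theta>\mu_*$ and $n\le\lambda$, then (4) gives

$$\mathcal K\equiv\sum_{|N|\sim n}\mathcal K_N,\qquad\mathcal K_N=h^{-d-1}\int e^{i\Phi_N/h}\,b_N\,d\xi\,d\xi'\,d\omega\,d\eta,\tag{9}$$

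$$\Phi_N=\varphi(p,\xi,\omega,\eta)-\varphi(p',\xi',\omega,\eta)-\tfrac43N\omega^{3/2}.$$

The other values of $N$ are removed by integrating by parts in $\omega$, using (8). The lower order part of $N\mathcal L$ has size $n/\lambda\le 1$ and is included in $b_N$. Thus $b_N$ has bounded derivatives in the *normalized variables*

$$Z=(z/T,\,x/\theta^2),\quad Z'=(z'/T,\,x'/\theta^2),\quad\xi/\mu,\quad\xi'/\mu,\quad\omega/\theta^2,\quad\eta.\tag{10}$$

We use the following elementary bound repeatedly. Suppose that all derivatives of an amplitude $A$ are bounded, and that all derivatives of order at least two of a real phase $\phi$ are bounded. Then

$$\Big|\int e^{i\phi}A\Big|\lesssim_j\int_{\operatorname{supp}A}\langle\nabla\phi\rangle^{-j}\qquad\text{for all }j.\tag{11}$$

To prove it, integrate by parts with $\langle\nabla\phi\rangle^{-2}(1-i\nabla\phi\cdot\nabla)$.

**Lemma 7.** *Suppose that (9) applies and $\mu\gtrsim\max(\theta^2/T,\mu_*)$.*

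*(a) For fixed $p,p'$, all but $O(1+n\rho^2)$ of the terms $\mathcal K_N(p,p')$ are negligible.*

*(b) For (W) with $d=2$ and fixed $p'$, the kernel $\mathcal K(p,p')$ is negligible unless $t$ lies in a set of measure $O(nT\rho^2)$. The same holds with $p$ and $p'$ exchanged.*

*Both statements hold for any amplitude that is smooth at the scales $(h/\mu)^{1/2}$ in $\xi,\xi'$, $\ \theta(h/T)^{1/2}$ in $\omega$, and $(h/T)^{1/2}$ in $\eta$.*

*Proof.* At these scales, $\Phi_N/h$ satisfies the hypothesis of (11). Since $\mu^3/h\gtrsim h^{-3\varepsilon}$, the term $\mathcal K_N$ is negligible unless some point of the support satisfies

$$|\partial_\xi\Phi_N|+|\partial_{\xi'}\Phi_N|\lesssim\mu^2,\qquad|\nabla_{\omega,\eta}\Phi_N|\lesssim T\rho^2 .$$

For (W), homogeneity lets us take $\kappa=1$. The first condition says that $\zeta(p)$ and $\zeta(p')$ are $O(\mu^2)$.

(a) We have $\partial_\sigma\Phi_N=\partial_\sigma\Theta|_{\omega=0}+O(T\theta^2)$, and $\theta\lesssim\rho$. By (8), $\sigma$ is determined up to $O(\rho^2)$. Then $\omega=xb+O(\mu^2)$ is determined up to $O(\mu^2)$. Finally,
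$$2N\sqrt\omega=\partial_\omega\Theta+O(\mu+T\rho^2)$$
determines $N$ up to $O(1+n\rho^2)$.

(b) There is no variable $\sigma$, so $p'$ alone determines $\omega$ up to $O(\mu^2)$. Note that $\mu\lesssim T\rho^2$. For each $N$, the vector $\nabla_{\omega,\eta}\Psi_0(z,\omega,1)$ is therefore determined up to $O(T\rho^2)$. By (3), so is $z$. There are $O(n)$ values of $N$. ∎

**Lemma 8 (no caustics).** *Let $\mu\ge C_2\theta^2/T$. For (W), $|\mathcal K|\lessapprox\mathcal F/\rho$. For (S), $|\mathcal K_N|\lessapprox\mathcal F/\rho$ whenever (9) applies.*

*Proof.* We first choose a variable $v$ and compute the Hessian in $(v,\sigma)$ of the main phase.

For (S), fix $N$ and put $v=\omega/\theta^2$ and $\vartheta=\theta$. The main phase is $\Theta-\frac43N\omega^{3/2}$. Its second $v$-derivative has size $T\theta^2$, and its mixed derivatives are $O(T\theta^2)$.

For (W), do not use (9). Fix $k$ and put $v=\kappa$ and $\vartheta=\sqrt{\omega_k}$, so that $\vartheta\lesssim\theta\lessapprox\vartheta$. The main phase is $\Theta=\kappa\,\Theta_1(\omega_k\kappa^{-2/3},\sigma)$, where $\Theta_1=\Theta|_{\kappa=1}$. Since $T\vartheta^2\ge h^{1-\varepsilon}$, nonstationary phase in $\sigma$ lets us restrict to a ball of radius $c\vartheta$ about the critical point of $\Theta_1(0,\cdot)$, with $c$ small. On this ball

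$$\partial_\kappa^2\Theta=-\tfrac29\omega_k\kappa^{-5/3}\partial_\omega\Theta_1+O(T\vartheta^4),\qquad\partial_\kappa\partial_\sigma\Theta=O(cT\vartheta).$$

In both cases, rescale $v$ by $\vartheta^{-1}(h/T)^{1/2}$ and $\sigma$ by $(h/T)^{1/2}$. The main phase divided by $h$ then has bounded derivatives of order at least two. Its Hessian is a small perturbation of a block diagonal matrix with two uniformly definite blocks. Hence its gradient is bi-Lipschitz.

Now integrate in $\xi$ and $\xi'$. Suppose first that $\mu\gg\mu_*$, so that $|\xi|\sim\mu$ on the support. By stationary phase, each of these integrals is, up to a negligible error,

$$(h/\mu)^{1/2}\sum_\pm e^{\pm\frac{2i}{3h}\zeta^{3/2}}c_\pm,$$

with $c_\pm$ supported in $\zeta\sim\mu^2$ and smooth at that scale. Extend $\zeta^{3/2}$ from this support as $\mu^3$ times a compactly supported smooth function of $\zeta/\mu^2$.

All derivatives of $\zeta$ in $(v,\sigma)$ are $O(\theta^2)$. So the new amplitudes and phases vary at scale $\rho^2$, and $\rho^2\ge\theta^{-1}(h/T)^{1/2}$. The new phases have second derivatives $O(\mu^3\rho^{-4})=O(T\theta^2/C_2)$. They are thus a small perturbation of the main phase.

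If $\mu\lesssim\mu_*$, we regard the whole $\xi$-integral as $(h/\mu)^{1/2}$ times an amplitude. This costs $h^{-C\varepsilon}$ for each of finitely many derivatives.

By (11), the integral in $(v,\sigma)$ is $\lessapprox\theta^{-1}(h/T)^{(\nu+1)/2}$. The remaining factor is $h^{-d}\theta^{-1}(h/\mu)\lambda$ for (W), after summing in $k$, and $h^{-d-1}(h/\mu)\theta^2$ for (S). Both equal $h^{-d}\theta/\rho$. ∎

## 5. Caustics

**Lemma 9.** *Let $\mu<C_2\theta^2/T$. For both equations,*
$$\|K\|_{\infty,\infty}\lesssim\mathcal F(T/h)^{1/4},\qquad\|K\|_{4,4}\lessapprox(T\mathcal F)^{1/2}.$$

*Proof.* Widen the cutoff in (6), and so take $\mu=\theta^2/T$ in the definition of $\mathcal K$. Then $\rho=1/n\le1/C_3$ and $\Lambda:=\mu^3/h\gtrsim h^{-3\varepsilon}$. Since $n\lesssim\theta/\mu_*$, formula (9) applies. By Lemma 7, only $O(1)$ values of $N$ contribute at each $(p,p')$.

*Step 1: the phase.* Fix $p,p',N$, and also $\kappa$ for (W). Put

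$$\xi=\mu X_1,\quad\xi'=\mu X_2,\quad\omega=\mu^2X_3,\quad\sigma=\theta\rho^2X_4,\quad\Phi_N=\mu^3\phi(X).$$

Then $X\in\mathbb R^{\nu+3}$ and $|X_1|,|X_2|\lesssim1$. Apart from the integration in $\kappa$,

$$\mathcal K_N=\frac{\mathcal F}\rho\,\Lambda^{(\nu+3)/2}\int e^{i\Lambda\phi}\,b_N\,dX.\tag{12}$$

Direct differentiation, using (8) and $|x|,|x'|\lesssim\theta^2$, gives

$$\phi''=\begin{pmatrix}2X_1&0&-1&0\\0&-2X_2&1&0\\-1&1&-c&0\\0&0&0&Q\end{pmatrix}+O(\theta),\qquad c=\frac{N\mu}{\sqrt\omega},\quad|c|\sim1.\tag{13}$$

The entries are smooth in the variables (10), and the error is $O(\theta)$ with all derivatives. The $X$-derivatives of $c$ and $Q$ are $O(\rho^2)$.

The lower right block of (13) shows that $\{|\nabla\phi|\le1\}$ has bounded diameter. By (11), only a neighbourhood of this set matters. Translate $(X_3,X_4)$ so that the set is bounded. On any fixed ball, $\phi$ is then $O(\theta+\rho^2)$-close in $C^\infty$ to a polynomial

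$$\phi_0=\tfrac13(X_1^3-X_2^3)-(X_1-X_2)X_3-\tfrac c2X_3^2+\tfrac12QX_4\cdot X_4+\text{affine terms}.$$

Up to additive constants, these polynomials form a compact family.

The functions $X_1,\partial_1\phi_0,\partial_3\phi_0,\partial_4\phi_0$ are global coordinates. When the last three are fixed, $\partial_2\phi_0$ becomes a quartic

$$\Pi(X_1)=X_1^2-(cX_1^2+X_1+c_1)^2+c_2 .$$

Its third derivative vanishes only at $X_1=-1/(2c)$, and there $\Pi'=-1/c\neq0$. By compactness and Rolle's theorem, $\phi$ has the following properties on our ball when $\theta$ and $\rho$ are small.

1. The functions $X_1,\partial_1\phi,\partial_3\phi,\partial_4\phi$ are coordinates.
2. The map $\nabla\phi$ is at most four-to-one.
3. Near a critical point, stationary phase applies in all variables but one, and leaves a phase with a nonvanishing derivative of order at most four.

Property 3 and van der Corput's lemma give

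$$|\mathcal K_N|\lesssim\mathcal F\rho^{-1}\Lambda^{1/4}=\mathcal F(T\theta^2/h)^{1/4}.$$

This proves the first assertion. It is the swallowtail bound of [ILP1, ILLP].

*Step 2: cutting along the caustic.* Let $D=\det\phi''$. By (13),

$$D=c^{-1}\det Q\,\big[(2cX_1+1)(2cX_2-1)+1\big]+O(\theta).\tag{14}$$

Insert a dyadic partition of unity to the sets $|D|\sim\delta$, for $h^{-\varepsilon}\Lambda^{-1/2}\le\delta\lesssim1$. The lowest piece covers $|D|\lesssim\delta$. Call the pieces $\mathcal K_{N,\delta}$, and put $\mathcal K_\delta=\sum_N\mathcal K_{N,\delta}$. Their amplitudes are allowed in Lemma 7. We claim that

$$\|\mathcal K_\delta\|_{\infty,\infty}\lessapprox\frac{\mathcal F}{\rho\delta},\qquad\|\mathcal K_\delta\|_{2,2}\lesssim T\rho\delta.\tag{15}$$

Interpolating these bounds and summing in $\delta$ proves the lemma.

By (11), the integral in (12), with the cutoff inserted, is bounded by $\int\langle\Lambda^{1/2}\nabla\phi\rangle^{-j}dX$ over the support. Where $|D|\sim\delta$, property 2 and the area formula bound this by $\delta^{-1}\Lambda^{-(\nu+3)/2}$. For the lowest piece, property 1 gives the bound $\Lambda^{-(\nu+2)/2}$. This proves the first half of (15).

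*Step 3: the $L^2$ bound.* Fix $N$. Divide each variable in (10) into cells of side $\delta$. Use sharp cutoffs in $Z,Z'$ and smooth cutoffs in the other variables. Consider

$$\Gamma=\big(T^{-1}\nabla_{\omega,\eta}\Phi_N,\ \theta^{-2}\partial_\xi\Phi_N\big).$$

This map is Lipschitz in the variables (10). It is bi-Lipschitz in $Z$, by (3) and $b>0$. Its $X_1$-derivative is $O(\rho^2)$.

Call a product of cells *active* if $D$, $\Gamma$ and $\theta^{-2}\partial_{\xi'}\Phi_N$ are all $O(\delta)$ on it. Inactive products are negligible: either the amplitude vanishes, or each integration by parts gains a factor $O(h/(\mu^3\delta^2))=O(h^{2\varepsilon})$.

Fix the cells of $(Z',\xi',\omega,\eta)$. We show that only $O(1)$ cells of $(Z,\xi)$ are active. We may assume that $\delta$ is small. Then (14) forces $|2cX_2-1|\gtrsim1$, so that $|\partial_{X_1}D|\gtrsim1$. For two active cells, the conditions on $D$ and $\Gamma$ give

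$$|\Delta X_1|\lesssim\delta+|\Delta Z|,\qquad|\Delta Z|\lesssim\delta+\rho^2|\Delta X_1|.$$

Both differences are therefore $O(\delta)$. The same count holds with primed and unprimed variables exchanged.

On each product of cells, expand the amplitude in a Fourier series in $(Z,Z')/\delta$. The coefficients decay rapidly and uniformly, and the exponentials can be absorbed into the test functions $F,F'$. So we may assume that the amplitude is independent of $p$ and $p'$ on each product.

Put $UF(\xi,\omega,\eta)=\int e^{-i\varphi/h}F\,dp$. Let $\mathsf q,\mathsf q'$ be the spatial cells of a product, and let $\mathsf c,\mathsf c'$ be its cells in $(\xi,\omega,\eta)$ and $(\xi',\omega,\eta)$. By Cauchy–Schwarz, this product contributes at most a constant times

$$h^{-d-1}\mu\delta\,\|U(\mathbf 1_{\mathsf q}F)\|_{L^2(\mathsf c)}\|U(\mathbf 1_{\mathsf q'}F')\|_{L^2(\mathsf c')}$$

to $|\langle\mathcal K_{N,\delta}F',F\rangle|$. Hörmander's theorem gives

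$$\sum_{\mathsf q,\mathsf c}\|U(\mathbf 1_{\mathsf q}F)\|^2_{L^2(\mathsf c)}\lesssim h^{d+1}\|F\|_2^2 .$$

Together with the count above, this yields $\|\mathcal K_{N,\delta}\|_{2,2}\lesssim\mu\delta$. Summing over $|N|\sim n$ gives $n\mu\delta=T\rho\delta$, which completes (15). ∎

## 6. Proof of Proposition 6 for waves

If $\mu<C_2\theta^2/T$, the first two bounds are Lemma 9.

If $\mu\ge C_2\theta^2/T$, interpolating (7) with Lemma 8 gives $\|K\|_{4,4}\lessapprox(T\rho\cdot\mathcal F/\rho)^{1/2}$. Also $\rho^{-1}\le T/\theta$ and $\rho^{-1}\le\theta h^{-1/3}$, so $\rho^{-1}\le(T/h)^{1/6}$. Lemma 8 then gives the $(\infty,\infty)$ bound.

It remains to bound $\|K\|_{5,\infty}$ when $d=2$. In this case $\mathcal F=h^{-3/2}T^{-1/2}$.

*Case $\mu<C_2\theta^2/T$.* On an interval of length $\theta$, Lemma 5 and Bernstein's inequality bound $A_\mu E_\theta$ by $h^{-3/4}$ in $L^4L^\infty$ and by $\mu^{1/2}h^{-1}$ in $L^\infty L^\infty$. So it is bounded by $\mu^{1/10}h^{-4/5}$ in $L^5L^\infty$. Summing over $n$ such intervals gives

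$$\|K\|_{5,\infty}\lesssim(n^2\mu)^{1/5}h^{-8/5}\lesssim h^{-8/5}.$$

*Case $\mu\ge C_2\theta^2/T$.* We use two bounds. First, (7), Lemma 8 and Bernstein's inequality in $(x,y)$ give

$$\|K\|_{5,\infty}\lessapprox\Big(\frac\mu{h^2}\Big)^{2/5}(T\rho)^{2/5}\Big(\frac{\mathcal F}\rho\Big)^{3/5}=h^{-8/5}\Big(\frac{T\theta^2\mu^2}h\Big)^{1/10}.\tag{16}$$

Second, for fixed $p'$ the kernel is negligible outside a set of times of measure $O(nT\rho^2)$. This is trivial if $n\rho^2\ge1$. Otherwise $\theta>\mu_*$ and $n\le\rho^{-2}\le\lambda$, so Lemma 7(b) applies.

By Minkowski's inequality, $\mathcal K$ and its adjoint map $L^1L^1$ to $L^{5/2}L^\infty$ with norm $\lessapprox(nT\rho^2)^{2/5}\mathcal F/\rho$. Interpolating the bound for $\mathcal K$ with the dual of the bound for its adjoint gives

$$\|K\|_{5,\infty}\lessapprox(nT\rho^2)^{2/5}\,\frac{\mathcal F}\rho=h^{-8/5}\Big(\frac{hT^3}{\theta^2\mu^2}\Big)^{1/10}.\tag{17}$$

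The geometric mean of (16) and (17) is $h^{-8/5}T^{1/5}\le h^{-8/5}$. ∎

## 7. Proof of Proposition 6 for Schrödinger

Put $\ell=(hT)^{1/2}$, so that $\mathcal F=\ell^{-d}$.

### 7.1. The case $\theta^3>\ell$

Here $n\le(T/h)^{1/6}$, and (9) applies. If $\mu<C_2\theta^2/T$, interpolating the two bounds of Lemma 9 gives the $(8,8)$ bound, and the $(\infty,\infty)$ bound is immediate.

Otherwise $1/n\le\rho\lesssim1$. Lemmas 7 and 8 give

$$|\mathcal K|\lessapprox\mathcal F\rho^{-1}(1+n\rho^2)\lesssim n\mathcal F .$$

Interpolating with (7),

$$\|K\|_{8,8}\lessapprox T^{1/4}\mathcal F^{3/4}\big(\rho^{-1/2}+n^{3/4}\rho\big)\lesssim T^{1/4}\mathcal F^{3/4}n^{3/4}.$$

Both required bounds follow.

### 7.2. The case $\theta^3\le\ell$

**Lemma 10.** *If $\theta^3\le\ell$ and $6\le r\le\infty$, then*
$$\|K\|_{r,r}\lessapprox n^{2/r}M_r^2,\qquad M_r=\ell^{-m\alpha}(\theta/h)^{1/2}\theta^{3/r}\lambda^{-2/r}.$$

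This completes the proof of Proposition 6. Indeed,

$$n^{1/4}M_8^2=T^{1/4}\ell^{-3m/4}h^{-1/2}\le T^{1/4}\mathcal F^{3/4}(T/h)^{1/8},$$

and $\theta\le(h/T)^{1/6}$ gives $M_\infty^2=\mathcal F\theta(T/h)^{1/2}\le\mathcal F(T/h)^{1/3}$.

*Proof of Lemma 10.* Drop the bounded operators $A_\mu$, and split $I$ and $J$ into $O(n)$ intervals of length $\theta$. The $n\times n$ matrix of ones has norm $n^{2/r}$ from $\ell^{r'}$ to $\ell^r$. So it suffices to prove

$$\|\mathbf 1_{I_1}E_\theta E_\theta^*\mathbf 1_{I_2}\|_{r,r}\lessapprox M_r^2$$

on $B\times B'$, for two such intervals $I_1,I_2$, with centres $t_1,t_2$. Subtract from $\Psi$ its value at the centre of $B$, so that all its $(\omega,\eta)$-derivatives are $O(T)$.

*Step 1: grouping wave packets into tubes.* The *ray* with parameters $(\omega,\eta,Y)$ is the curve $\partial_\eta\Psi_0(t,y,\omega,\eta)=Y$. It is a graph over $t$.

Let $\tau=(y_1,y_2)$. Let $(\omega,\eta_\tau(\omega),Y_\tau(\omega))$ be the ray through $(t_1,y_1)$ and $(t_2,y_2)$. By (8) and the implicit function theorem, $\eta_\tau$ has bounded derivatives in $\omega$, and $\tau\mapsto(T\eta_\tau,Y_\tau)$ is bi-Lipschitz.

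Let $y_\tau(t)$ be the ray with $\omega=0$. For $\omega\lesssim\theta^2$ the velocities differ by $O(\theta^2)$. So on the doubled intervals $2I_1$ and $2I_2$, all rays with label $\tau$ stay within $O(\theta^3)=O(\ell)$ of $y_\tau$.

For each $k$, resolve the identity of $L^2(d\eta)$ by the coherent states

$$(\ell/h)^{m/2}\,\chi\big(\ell(\eta-\eta_1)/h\big)\,e^{-iY\cdot\eta/h},\qquad\|\chi\|_2=1,$$

with measure $(2\pi h)^{-m}d\eta_1\,dY$. By nonstationary phase, the image of such a state under $E_\theta$ is negligible at distance more than $h^{-\varepsilon}\ell$ from the ray $(\omega_k,\eta_1,Y)$. Discard the rays that miss $2B$ or $2B'$, and change variables from $(\eta_1,Y)$ to $\tau$. On $B\times B'$ we obtain

$$E_\theta E_\theta^*\equiv\int\mathcal T_\tau\mathcal T_\tau^*\,d\mathfrak m(\tau),\qquad d\mathfrak m=\ell^{-2m}d\tau.\tag{18}$$

Here $\mathcal T_\tau$ acts on $\ell^2$. It sends the $k$-th basis vector to a bounded multiple of the image of the state $(\eta_\tau(\omega_k),Y_\tau(\omega_k))$.

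*Step 2: one tube.* We claim that

$$\|\mathbf 1_{2I_j}\mathcal T_\tau c\|_{L^r}\lessapprox M_r\|c\|_{\ell^2},\qquad j=1,2.\tag{19}$$

Take $j=1$. Substitute $\eta=\eta_\tau(\omega)+hv/\ell$ and $y=y_\tau(t)+y_0$. Only $|v|\lesssim1$ and $|y_0|\lessapprox\ell$ matter. Fix $v$ and $y_0$. Rescale $t-t_1$ and $\xi$ by $\theta$, and $x$ and $\omega$ by $\theta^2$, keeping the same letters.

Remove from the phase a function of $t$ alone and a function of $\omega$ alone. By (3) and Taylor's formula, the phase becomes $\lambda\phi$, where

$$\phi=\omega(c_1t-\xi)+\tfrac13\xi^3+c_2x\xi+O(\theta)\quad\text{in }C^\infty .$$

Here $c_2\sim1$ is a value of $b$. Also $|c_1|\sim1$, because the vector $(1,\dot y_\tau)$ annihilates $\nabla_z\partial_\eta\Psi_0$ along the ray, and hence does not annihilate $\nabla_z\partial_\omega\Psi_0$.

The normalizations and changes of variables contribute the factor $\ell^{-m\alpha}(\theta/h)^{1/2}\theta^{3/r}$. It remains to show that, for a smooth compactly supported amplitude $A$,

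$$\Big\|\sum_kc_k\int (e^{i\lambda\phi}A)(t,x,\xi,\omega_k)\,d\xi\Big\|_{L^r_{t,x}}\lesssim\lambda^{-2/r}\|c\|_{\ell^2}.$$

The rescaled $\omega_k$ are $\gtrsim1/\lambda$ apart. So $C(S)=\chi(S)\sum_kc_ke^{i\lambda\omega_kS}$ satisfies $\|C\|_2\lesssim\|c\|_{\ell^2}$. If $\chi=1$ on a large interval, Fourier inversion rewrites the sum, up to a negligible error, as

$$\frac\lambda{2\pi}\iiint e^{i\lambda(\phi-S\omega)}A\,C(S)\,d\omega\,d\xi\,dS .$$

Stationary phase in $(\omega,\xi)$ is nondegenerate. It leaves $\int e^{i\lambda\phi_1}A_1\,C(S)\,dS$, with $A_1$ smooth and

$$\phi_1=\tfrac13(c_1t-S)^3+c_2x(c_1t-S)+O(\theta).$$

The vectors $\partial_S\nabla_{t,x}\phi_1$ and $\partial_S^2\nabla_{t,x}\phi_1$ are linearly independent. Under this condition, the Carleson–Sjölin–Hörmander theorem [H] bounds the operator from $L^2$ to $L^r(\mathbb R^2)$ by $\lambda^{-2/r}$ for $r\ge6$. This proves (19).

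*Step 3: projections adapted to a tube.* Cover $z$-space by cubes $\mathsf q$ of side $\ell$, with centres $z_{\mathsf q}$ and cutoffs satisfying $\sum\chi_{\mathsf q}^2=1$. Write $\mathsf q\sim\tau$ if $\mathsf q$ is within $Ch^{-\varepsilon}\ell$ of the graph of $y_\tau$ over $I_1$.

Since $\theta^3\le\ell\le h/\ell$, the semiclassical $z$-frequencies of $\chi_{\mathsf q}\mathcal T_\tau c$ lie within $h^{1-\varepsilon}/\ell$ of the curve

$$\omega\mapsto\nabla_z\Psi_0(z_{\mathsf q},\omega,\eta_\tau(\omega)),\qquad0\le\omega\lesssim\theta^2.\tag{20}$$

This curve is within $O(\theta^4)=O(h/\ell)$ of a line segment. Its neighbourhood is therefore comparable to a rectangular box. Let $\pi_{\tau,\mathsf q}$ be a smooth Fourier multiplier adapted to this box and equal to $1$ on it. Its convolution kernel has $L^1$ norm $O(1)$. Put

$$P_\tau=\sum_{\mathsf q\sim\tau}\chi_{\mathsf q}\,\pi_{\tau,\mathsf q}\,\chi_{\mathsf q},$$

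and define $P'_\tau$ in the same way over $I_2$. Then $\mathbf 1_{I_1}\mathcal T_\tau\equiv\mathbf 1_{I_1}P_\tau\mathcal T_\tau$, and likewise on $I_2$.

*Step 4: the bilinear inequality.* We claim that

$$\int\|P_\tau F\|_s\,\|P'_\tau F'\|_s\,d\mathfrak m(\tau)\lessapprox\|F\|_s\|F'\|_s,\qquad1\le s\le2.\tag{21}$$

For $s=1$, we have $\|P_\tau F\|_1\lesssim\sum_{\mathsf q\sim\tau}\|\chi_{\mathsf q}F\|_1$. A cube over $I_1$ and a cube over $I_2$ determine the ray $y_\tau$, and hence $\tau$, up to $O(h^{-\varepsilon}\ell)$. This set of $\tau$ has $\mathfrak m$-measure $\lessapprox1$, which gives (21).

For $s=2$, fix a cube $\mathsf q$ and a frequency. Suppose that $\mathsf q\sim\tau$ and that the frequency lies in the support of $\pi_{\tau,\mathsf q}$. It is then close to a point of (20). By (3), the corresponding pair $(\omega,\eta_\tau(\omega))$ is determined up to $O(h^{1-\varepsilon}/\ell)$.

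The ray with these parameters passes within $O(h^{-\varepsilon}\ell)$ of $\mathsf q$, and $Th/\ell=\ell$. So $\tau$ is again determined up to $O(h^{-\varepsilon}\ell)$. Plancherel's theorem gives $\int\|P_\tau F\|_2^2\,d\mathfrak m\lessapprox\|F\|_2^2$, and likewise for $P_\tau'$. Now (21) follows by Cauchy–Schwarz.

For $1<s<2$, apply complex interpolation to the bilinear map

$$(F,F')\mapsto P_\tau F\otimes P'_\tau F'\in L^1\big(d\mathfrak m;L^s(dp\,dp')\big).$$

Finally, let $F$ and $F'$ be supported over $I_1$ and $I_2$, in $B$ and $B'$ respectively. By (18), (19) and (21) with $s=r'$, we have, up to negligible terms,

$$|\langle E_\theta E_\theta^*F',F\rangle|\le\int\|\mathcal T_\tau^*P_\tau F\|_{\ell^2}\,\|\mathcal T_\tau^*P'_\tau F'\|_{\ell^2}\,d\mathfrak m\lessapprox M_r^2\,\|F\|_{r'}\|F'\|_{r'}.$$

This proves Lemma 10, and with it Theorem 1. ∎

## 8. Proof of Theorem 2

We transplant the examples of [I1] and [ILP3] to $\Omega$. Take a glancing point with time frequency $-1$, and a nonzero cutoff $\chi\ge0$ with small support near $0$.

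In both examples below, integration by parts in $\eta$ shows that $\mathcal Ef$ is negligible outside a small neighbourhood of the gliding ray through $p_0$. For small $|t|$ it is therefore an approximate Dirichlet solution on all of $\Omega$, with time frequency near $-1$. By Duhamel's formula it differs negligibly from a true solution. By Lemma 5, the $L^2$ norm of that solution is $\lessapprox\|f\|$.

**Schrödinger.** Take $f_1=h^{-m/4}\chi((\eta-\eta_0)/\sqrt h)$ and $f_k=0$ for $k>1$. Within $c\sqrt h$ of the ray, the phase is nearly constant in $\eta$. Hence, at every small time, $|\mathcal Ef|\gtrsim h^{-1/3-m/4}$ on a set of measure $\gtrsim h^{2/3+m/2}$. Estimate (1) then forces $(\frac23+\frac m2)\alpha\le d\alpha-\frac1q$, that is, $\frac1q\le(\frac d2-\frac16)\alpha$.

**Waves, $d=2$.** Here $\eta=\kappa$, and we may take $\eta_0=1$. Define $v=v(\omega,\kappa)$ by $\omega=\kappa^{2/3}(h^{1/3}+h^{2/3}v)$, and take

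$$f_k(\kappa)=\frac{2\pi Ai'(-s_k)}{L'(s_k)}\,\chi(\kappa-1)\,\chi(v(\omega_k,\kappa)).$$

For each $\kappa$ there are $O(h^{-1/6})$ nonzero terms, each of size $O(h^{1/12})$. So $\|f\|\lesssim1$. By (4),

$$\mathcal Ef=h^{-5/6}\sum_N\iint G\,e^{-iN\mathcal L}\,\chi(\kappa-1)\chi(v)\,\kappa^{2/3}\,dv\,d\kappa .$$

Evaluate $\Psi$, $\partial_\omega\Psi$ and $\zeta$ at $(\omega,\kappa)=(h^{1/3},1)$. Put

$$A_N=\Psi-\tfrac43Nh^{1/2},\qquad B_N=\partial_\omega\Psi-2Nh^{1/6}.$$

For $1\le N\le ch^{-1/6}$, the phase of the $N$-th term is, up to a constant,

$$\kappa\big(h^{-1}A_N+h^{-1/3}vB_N\big)+O(Nh^{1/6}).$$

Consider the region

$$|A_N|\le ch,\qquad|B_N|\le ch^{1/3},\qquad|\zeta|\le ch^{2/3}.$$

There this phase is nearly constant and the Airy factor is close to $Ai(0)\ne0$. The terms with $N'\ne N$ are negligible, because the $v$-derivative of their phase has size $h^{-1/6}|N-N'|$. So $|\mathcal Ef|\gtrsim h^{-5/6}$ in this region.

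By (3) and Euler's identity, $(\Psi,\partial_\omega\Psi,\zeta)$ are space-time coordinates, and $(\Psi,\zeta)$ are coordinates on each time slice. The region therefore has slices of area $\gtrsim h^{5/3}$ throughout a time interval of length $\sim h^{1/3}$. These intervals are $\gtrsim h^{1/6}$ apart, and there are $\sim h^{-1/6}$ of them. Hence

$$\|\mathcal Ef\|_{L^qL^r}\gtrsim h^{\frac1{6q}-\frac53\alpha}.$$

Estimate (1) forces $\frac53\alpha-\frac1{6q}\le2\alpha-\frac1q$, that is, $\frac1q\le\frac25\alpha$. ∎
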